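# Bilinear averages in finite fields: all curves, a gain in prime fields, and a counterexample to the Bourgain–Chang conjecture

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $k$ be a finite field of order $q$ and characteristic $p$, with a nontrivial additive character $\psi$. For $P,Q\in k(y)$, let $Y$ be the affine line minus their poles, and put

$$K(a,b)=\frac1q\sum_{y\in Y(k)}\psi(aP(y)+bQ(y)),\qquad T_{P,Q}(f_1,f_2)(s)=\sum_{a\ne0}f_1(a)f_2(s-a)K(a,s-a).$$

The norms $\|\cdot\|_r$ use counting measure, and $\|T_{P,Q}\|$ is the $\ell^2\times\ell^2\to\ell^2$ norm. We write $T$ for $T_{y^2,y}$ over $\mathbb F_p$, which is the operator of Kavrut and Wu [KW].

### Previous results

The estimate $\|T\|\lesssim p^{-\gamma}$ was proved with

- $\gamma=1/10$ by Bourgain and Chang [BC];
- $\gamma=1/8$ by Dong, Li and Sawin [DLS];
- $\gamma=3/16$ by Kavrut and Wu [KW];
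- $\gamma=1/4$ by Lewko [L1].

Bourgain and Chang asked whether every $\gamma<1/2$ is admissible. This is Conjecture 1.1 of [KW].

The proofs of $3/16$ and $1/4$ rely on explicit quadratic Gauss sums, and [KW] points out that its method does not cover even $(y^3,y)$. For general polynomial pairs, Peluse [Pe] obtained $1/16$, and the best exponent I know of is $1/8$ [DLS]. Hong and Lim [HL] obtained a power saving for the corresponding counting problem with rational functions.

### New results

**Theorem A (every curve).** Suppose $P,Q\in k(y)$ have degree at most $D$, the functions $1,P,Q$ are linearly independent, and $p>p_0(D)$. Then

$$\|T_{P,Q}(f_1,f_2)\|_2\le C_D\,q^{-1/4}\|f_1\|_2\|f_2\|_2 .$$

If $P,Q$ are defined over a subfield of order $\sqrt q$, then $\|T_{P,Q}\|\ge q^{-1/4}-O_D(q^{-1/2})$.

Thus, for every pair, $1/4$ is the optimal exponent valid in all extension fields.

**Corollary.** Under the same hypotheses, every $A\subset k$ with $|A|\ge C_Dq^{5/6}$ contains three distinct elements $x,\ x+P(y),\ x+Q(y)$.

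For general polynomial pairs the previous exponent was $11/12$ [DLS].

Interpolating Lewko's theorem with the trivial $\ell^1\times\ell^2$ estimate bounds $T:\ell^r\times\ell^2\to\ell^2$ by $O(p^{-1/(2r)})$ for $1\le r\le2$. The analogous bound is sharp in fields of square order: take $f_1=f_2$ to be the indicator of the annihilator of the subfield. In prime fields we pass this barrier.

**Theorem B (a gain in prime fields).** For every odd prime $p$,

$$\|T(f_1,f_2)\|_2\lesssim p^{-7/18}(\log p)^{4/3}\|f_1\|_{4/3}\|f_2\|_2 .$$

Since $7/18>3/8$, interpolation gives the bound $O_r(p^{-1/(2r)-\delta(r)})$ with $\delta(r)>0$ for every $1<r<2$. Also, if $|\operatorname{supp}f_1|\le p^{5/9-\varepsilon}$, Hölder's inequality gives

$$\|T(f_1,f_2)\|_2\lesssim p^{-1/4-\varepsilon/4}(\log p)^{4/3}\|f_1\|_2\|f_2\|_2 .$$

**Theorem C (the conjecture is false).** For every sufficiently large prime $p$,

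$$\|T\|\ge p^{-1/2+1/420}.$$

The previous lower bound was $p^{-1/2}\exp(c\log p/\log\log p)$ [BC].

**What is not proved.** I do not improve Lewko's exponent $1/4$ for the parabola when both inputs are unrestricted and measured in $\ell^2$. The best exponent for that problem in prime fields remains open. It lies in $[\frac14,\frac12-\frac1{420}]$.

The main new tool is Theorem D below: a power saving for the norm of an algebraically defined matrix improves itself to the next half-integer exponent. Lewko [L1] remarks that iterating $TT^*$ leads to singular exponential sums in many variables, for which estimates were unavailable. Theorem D removes the need to analyse them.

## 2. Operator norms improve themselves

Let $k_n$ be the extension of $k$ of degree $n$. Put $q_n=q^n$ and $\psi_n=\psi\circ\operatorname{Tr}_{k_n/k}$.

Let $V\subset\mathbb A^N$ be defined over $k$ by at most $D$ equations. Let $\xi,\eta:\mathbb A^N\to\mathbb A^h$ and $\phi:\mathbb A^N\to\mathbb A^1$ be polynomial maps over $k$. Assume that $N$, $h$ and all degrees are at most $D$. Define matrices indexed by $k_n^h\times k_n^h$:

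$$B_n(x,x')=\sum_{\substack{v\in V(k_n)\\ \xi(v)=x,\ \eta(v)=x'}}\psi_n(\phi(v)).\tag{1}$$

**Theorem D.** Let $j$ be an integer. Suppose that $\|B_n\|=O(q_n^{(j+1)/2-\delta})$ as $n\to\infty$, where $\delta>0$ and the implied constant may depend on everything except $n$. Then $\|B_1\|\le C_Dq^{j/2}$, with $C_D$ depending only on $D$.

Besides the trace formula and Poincaré duality, we use two theorems.

**Deligne** [De, 3.3.1]. Let $\pi$ be a morphism of varieties over $k$, and let $\mathcal F$ be an $\ell$-adic sheaf that is mixed of integer weights $\le w$. Then $R^i\pi_!\mathcal F$ is mixed of integer weights $\le w+i$.

**Bombieri** [Bo]. The $L$-function of the exponential sums of a polynomial of degree at most $D$ on $\mathbb A^N$ is rational, with at most $C_D^N$ zeros and poles counted with multiplicity.

Suppose $W\subset\mathbb A^N$ is defined by $F_1=\dots=F_R=0$. Then

$$\sum_{W(k_n)}\psi_n(\Phi)=q_n^{-R}\sum_{(v,\lambda)\in k_n^{N+R}}\psi_n\Big(\Phi(v)+\sum_i\lambda_iF_i(v)\Big).$$

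So if $\Phi$ and the $F_i$ have degree at most $D$, Bombieri's theorem gives

$$\sum_{W(k_n)}\psi_n(\Phi)=\sum_ic_i\alpha_i^n\quad(n\ge1),\qquad\sum_i|c_i|\le C_D^{N+R},\tag{2}$$

with distinct $\alpha_i\in\mathbb C^\times$ and nonzero integers $c_i$.

For a nonnegative sequence $u_n$, write $\operatorname{ex}(u_n)=\limsup_n\log u_n/\log q_n$.

**Lemma 1.** Let $\pi:W\to\mathbb A^r$ be a morphism of affine varieties over $k$, and let $\Phi$ be regular on $W$. Put

$$F_n(x)=\sum_{v\in W(k_n),\ \pi(v)=x}\psi_n(\Phi(v)).$$

Then $\operatorname{ex}\big(\sum_{x\in k_n^r}|F_n(x)|^2\big)\in\mathbb Z\cup\{-\infty\}$.

*Proof.* Fix $\ell\ne p$ and identify $\overline{\mathbb Q}_\ell$ with $\mathbb C$. The function $F_n$ is the alternating sum of the trace functions of the sheaves $R^i\pi_!\mathcal L_{\psi(\Phi)}$. By Deligne's theorem, these have finite filtrations whose quotients are pure of integer weights. Partition $\mathbb A^r$ into finitely many smooth connected $k$-varieties on which all the quotients are lisse. The exponent of a finite sum of nonnegative sequences is the largest of their exponents, so it suffices to treat one stratum $X$, of dimension $d$.

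On $X$, decompose into irreducible constituents and cancel. This gives $F_n=\sum_ic_it_{i,n}$, where the $c_i$ are nonzero integers and the $t_{i,n}$ are the trace functions of pairwise nonisomorphic, arithmetically irreducible lisse sheaves $\mathcal F_i$. Each $\mathcal F_i$ is pure of an integer weight $w_i$. If the sum is empty, the exponent is $-\infty$. Otherwise let $w=\max w_i$.

A pair $(i,j)$ with $\min(w_i,w_j)<w$ contributes $O(q_n^{d+w-1/2})$ to $\sum_{X(k_n)}|F_n|^2$. If $w_j=w$, then $\overline{t_{j,n}}$ is $q_n^w$ times the trace function of $\mathcal F_j^\vee$. The trace formula and Deligne's theorem therefore give

$$q_n^{-d-w}\sum_{X(k_n)}|F_n|^2=\sum_{w_i=w_j=w}c_ic_j\operatorname{tr}(\mathrm{Fr}^n\mid H_{ij})+O(q_n^{-1/2}),\tag{3}$$

where $H_{ij}=H_c^{2d}(X_{\bar k},\mathcal F_i\otimes\mathcal F_j^\vee)(d)$.

By Poincaré duality, $H_{ij}$ is dual to $\operatorname{Hom}_{X_{\bar k}}(\mathcal F_i,\mathcal F_j)$, so its Frobenius eigenvalues have modulus one. The eigenvalue $1$ occurs exactly when there is a nonzero homomorphism $\mathcal F_i\to\mathcal F_j$ over $X$, that is, when $i=j$. Let $\mu_i\ge1$ be its multiplicity in $H_{ii}$.

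The sequence (3) is thus bounded, and its Cesàro means tend to $\sum_{w_i=w}c_i^2\mu_i>0$. Hence the exponent is the integer $d+w$. ∎

*Proof of Theorem D.* For $m\ge1$ put

$$s_m(n)=\operatorname{tr}(B_nB_n^*)^m,\qquad e_m=\operatorname{ex}(s_m(n)),\qquad\nu=\operatorname{ex}(\|B_n\|^2).$$

By hypothesis $\nu<j+1$. Since $\|B_n\|^{2m}\le s_m(n)\le q_n^h\|B_n\|^{2m}$, we have

$$m\nu\le e_m\le m\nu+h.\tag{4}$$

Suppose $\nu$ is finite. The number $s_m(n)$ is the squared Hilbert–Schmidt norm of the alternating product $B_nB_n^*B_n\cdots$ with $m$ factors. The entries of this product have the form in Lemma 1, with $W\subset V^m$ a variety of chains and $\Phi=\phi(v_1)-\phi(v_2)+\cdots$. Hence $e_m\in\mathbb Z$.

Cauchy–Schwarz on the singular values gives $s_m^2\le s_{m-1}s_{m+1}$, so $2e_m\le e_{m-1}+e_{m+1}$ for $m\ge2$. The integers $e_{m+1}-e_m$ are therefore nondecreasing, and by (4) they converge to $\nu$. Thus $\nu$ is an integer, and $\nu\le j$. Whether or not $\nu$ is finite, we obtain $e_m\le mj+h$.

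Next, $s_m(n)$ is an exponential sum over the variety of closed chains in $V^{2m}$. This variety has at most $2mD$ variables and $4mD$ equations, all of degree at most $D$. By (2),

$$s_m(n)=\sum_ic_i\alpha_i^n,\qquad\sum_i|c_i|\le C_D^{6mD}.$$

Considering the radius of convergence of $\sum_ns_m(n)z^n$ shows that every $|\alpha_i|\le q^{e_m}$. Taking $n=1$ gives

$$\|B_1\|^{2m}\le s_m(1)\le C_D^{6mD}q^{mj+h}.$$

Take $2m$-th roots and let $m\to\infty$. ∎

To verify the hypothesis of Theorem D, a weak standard estimate will suffice.

**Lemma 2.** Let $W$ be a closed subvariety of affine space over $k$, of dimension at most $d$, and let $\Phi$ be a polynomial. Suppose that on every $d$-dimensional irreducible component $W_0$ of $W_{\bar k}$, the function $\Phi$ is nonconstant and $\deg\Phi\cdot\deg W_0<p$. Then $\sum_{W(k_n)}\psi_n(\Phi)=O(q_n^{d-1/2})$.

*Proof.* After scaling $\Phi$, we may assume that $\psi$ is a character of $\mathbb F_p$ composed with the trace. By Deligne's theorem it suffices to show $H_c^{2d}(W_{\bar k},\mathcal L_{\psi(\Phi)})=0$.

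If this fails, then $\Phi=g^p-g$ on some $W_0$, with $g\in\bar k(W_0)$ nonconstant. On the domain of $g$, a general fibre $\{\Phi=\lambda\}$ is the disjoint union of the $p$ nonempty closed sets $\{g=\mu\}$ with $\mu^p-\mu=\lambda$. But by Bézout's inequality, that fibre has at most $\deg\Phi\cdot\deg W_0<p$ components. ∎

## 3. Proof of Theorem A and the corollary

Put $R=P-Q$. On $V=Y\times Y$, with coordinates $(y,z)$, set

$$\xi=P(y)-P(z),\qquad\eta=Q(y)-Q(z),\qquad\phi=tR(y),$$

where $t\in k$. Adjoining inverses of denominators as coordinates puts these data in the form (1), with complexity $O_D(1)$. Call the resulting matrices $B_n^{(t)}$. We regard $R$ as the function $(y,z)\mapsto R(y)$ on $V$.

**Proposition 3.** If $t\ne0$, then $\|B_1^{(t)}\|\le C_Dq^{1/2}$.

*Proof.* By Theorem D with $j=1$, it suffices to prove $\|B_n^{(t)}\|=O(q_n^{7/8})$. All varieties and functions below have degree $O_D(1)$, so the degree condition in Lemma 2 holds for $p>p_0(D)$.

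*Step 1: a mixed derivative is nonzero.* A rational function of degree less than $p$ with zero derivative is constant. Linear independence therefore shows that $P',Q'\neq0$, that $\rho=R'/Q'$ is nonconstant, and that $\rho'\ne0$. The Jacobian of $(\xi,\eta)$ is

$$J=Q'(y)Q'(z)\big(\rho(z)-\rho(y)\big)\not\equiv0.$$

On $U=\{J\ne0\}$, the map $(\xi,\eta)$ is étale and defines commuting derivations $\partial_\xi,\partial_\eta$. Explicitly,

$$\partial_\xi=\frac1{\rho(y)-\rho(z)}\Big(\frac{\partial_y}{Q'(y)}+\frac{\partial_z}{Q'(z)}\Big),\qquad\partial_\xi R=\Big(1-\frac{\rho(z)}{\rho(y)}\Big)^{-1}.$$

The derivation $\partial_\eta$ is a nonzero multiple of $\partial_y/P'(y)+\partial_z/P'(z)$.

If $\partial_\eta\partial_\xi R$ vanished identically, then $\rho'/(\rho P')$ would take the same value at $y$ and at $z$. Thus $d\rho/\rho=c\,dP$ for a constant $c\ne0$. This is impossible: $d\rho/\rho$ has only simple poles on $\mathbb P^1$, whereas $dP$ has a pole of order at least two at each pole of $P$. Hence $\partial_\xi\partial_\eta R\not\equiv0$.

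Write $B_n^{(t)}=B_n^U+B_n^Z$, splitting the sum (1) between $U$ and $Z=\{J=0\}$.

*Step 2: the open part.* We have

$$\|B_n^U\|^4\le\operatorname{tr}\big(B_n^U(B_n^U)^*\big)^2=\sum_{W(k_n)}\psi_n(t\Phi).$$

Here $W$ consists of the $(v_{11},v_{12},v_{21},v_{22})\in U^4$ such that $\xi_i:=\xi(v_{ij})$ is independent of $j$ and $\eta_j:=\eta(v_{ij})$ is independent of $i$. The phase is

$$\Phi=R(v_{11})-R(v_{12})-R(v_{21})+R(v_{22}).$$

The map $(\xi_1,\xi_2,\eta_1,\eta_2):W\to\mathbb A^4$ is a base change of $U^4\to\mathbb A^8$, so it is étale. Every geometric component of $W$ therefore has dimension four and dominates $\mathbb A^4$. In particular, it dominates the irreducible surface $U$ through $v_{11}$. Since

$$\partial_{\xi_1}\partial_{\eta_1}\Phi=(\partial_\xi\partial_\eta R)(v_{11}),$$

Step 1 shows that $\Phi$ is nonconstant on each component. Lemma 2 gives $\|B_n^U\|^4=O(q_n^{7/2})$.

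*Step 3: the exceptional curve.* The squared Hilbert–Schmidt norm of $B_n^Z$ is the sum of $\psi_n(tR(v)-tR(v'))$ over the $k_n$-points of

$$\{(v,v')\in Z^2:\ \xi(v)=\xi(v'),\ \eta(v)=\eta(v')\}.$$

This variety has dimension at most two. A two-dimensional geometric component is a product $Z_1\times Z_2$ of curves, with $\xi$ constant on $Z_1$. If $y$ were constant on $Z_1$, then so would be $P(z)$ and hence $z$, which is impossible. So $R$ is nonconstant on $Z_1$, and Lemma 2 gives $\|B_n^Z\|^2=O(q_n^{3/2})$. ∎

The remaining reduction follows [DLS] and [L1]. Normalize $\|f_1\|_2=\|f_2\|_2=1$, and put

$$F(x)=\sum_af_1(a)\psi(ax),\qquad G(x)=\sum_bf_2(b)\psi(bx),$$

$$\mathcal A(F,G)(x)=\frac1q\sum_{y\in Y(k)}F(x+P(y))G(x+Q(y)).$$

Writing $\mathbb E$ for the average over $k$, we have

$$\mathcal A(F-\mathbb EF,G)(x)=\sum_sT_{P,Q}(f_1,f_2)(s)\psi(sx).\tag{5}$$

For the upper bound we may assume $f_1(0)=0$. Expand

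$$F(x)\overline{F(x-\xi)}=\sum_tu_t(\xi)\psi(tx),\qquad G(x)\overline{G(x-\eta)}=\sum_tv_t(\eta)\psi(-tx).$$

By Parseval, $\sum_t\|u_t\|_2^2=\sum_t\|v_t\|_2^2=q$. Squaring (5) and averaging in $x$ gives

$$\|T_{P,Q}(f_1,f_2)\|_2^2=q^{-2}\sum_t\sum_{\xi,\eta}u_t(\xi)v_t(\eta)B_1^{(t)}(\xi,\eta).$$

By Proposition 3 and Cauchy–Schwarz, the terms $t\ne0$ contribute $O_D(q^{-2}\cdot q^{1/2}\cdot q)=O_D(q^{-1/2})$. The term $t=0$ equals

$$\sum_{a,b}|f_1(a)|^2|f_2(b)|^2|K(a,b)|^2=O_D(q^{-1}),$$

by Weil's bound $K(a,b)=O_D(q^{-1/2})$ for $(a,b)\ne(0,0)$. This proves the upper bound in Theorem A.

For $A_0,A_1,A_2\subset k$, let $\mathcal N$ count the pairs $(x,y)\in k\times Y(k)$ with $x\in A_0$, $x+P(y)\in A_1$ and $x+Q(y)\in A_2$. Put

$$\kappa=\max_b|K(0,b)-1_{b=0}|.$$

Then $\kappa=O_D(q^{-1/2})$, and $\kappa=0$ for $(P,Q)=(y^2,y)$. The map $G\mapsto\mathcal A(1,G)-\mathbb EG$ is a Fourier multiplier of norm $\kappa$. So (5) and Cauchy–Schwarz give

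$$\Big|\mathcal N-\frac{|A_0||A_1||A_2|}q\Big|\le q^{1/2}\big(\|T_{P,Q}\|+\kappa\big)\sqrt{|A_0||A_1||A_2|}.\tag{6}$$

Take all $A_i=A$ with $|A|\ge C_Dq^{5/6}$. Then $\mathcal N\ge|A|^3/(2q)$. Only $O_D(|A|)$ of the counted pairs have $P(y)Q(y)R(y)=0$, which proves the corollary.

Finally, suppose $P,Q$ are defined over a subfield of order $\sqrt q$, and take each $A_i$ to be that subfield. Then $\mathcal N\ge q-O_D(\sqrt q)$, and (6) gives the lower bound in Theorem A. ∎

## 4. Proof of Theorem B

We use Lewko's incidence theorem [L2]: $m$ points and $n$ lines in $\mathbb F_p^2$ determine

$$O\big((mn)^{2/3}+m+n+mn/p\big)$$

incidences. Put $e(x)=\psi(-x/4)$ and

$$\mathcal E\varphi(\alpha,\beta)=\sum_s\varphi(s)e(\alpha s^2+\beta s).$$

**Lemma 4.** If $\|\varphi\|_1\le1$ and $\|\varphi\|_2^2=\omega$, then

$$\|\mathcal E\varphi\|_6\lesssim(\log p)\big(p^{1/3}\omega^{5/12}+p^{1/6}\omega^{1/6}\big).$$

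*Proof.* We begin with an incidence argument in the style of Bombieri and Bourgain [BB]. Let $S\subset\mathbb F_p$ have size $N$. Let $r(u,v)$ count the triples in $S^3$ with

$$b_1+b_2-b_3=u,\qquad b_1^2+b_2^2-b_3^2=v.$$

These equations imply $2(b_1-u)(b_2-u)=u^2-v$. Hence $r(u,v)\le2N$. Moreover, $r(u,v)$ is at most twice the number of points of $\{(b_1+b_2,b_1b_2):b_i\in S\}$ on a line, and distinct pairs $(u,v)$ give distinct lines.

Put $\lambda_0=C(N^{1/2}+N^2/p)$ with $C$ large. For $\lambda_0\le\lambda\le2N$, the incidence theorem gives

$$\#\{r\ge\lambda\}\lesssim N^4/\lambda^3+N^2/\lambda\lesssim N^4/\lambda^3.$$

Since $\sum r=N^3$, dyadic summation yields

$$\sum r^2\lesssim\lambda_0N^3+N^4/\lambda_0\lesssim N^{7/2}+N^5/p.$$

Now take $S=\{\theta/2<|\varphi|\le\theta\}$, so that $\theta N\le2$ and $\theta^2N\le4\omega$. By orthogonality,

$$\|\mathcal E(\varphi1_S)\|_6^6\le p^2\theta^6\sum r^2\lesssim p^2\omega^{5/2}+p\,\omega.$$

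The points where $|\varphi|\ge\|\varphi\|_\infty/p$ are covered by $O(\log p)$ such sets. The rest of $\varphi$ has $\ell^1$ norm at most $\|\varphi\|_\infty\le\omega^{1/2}\le\omega^{5/12}$, so it contributes at most $p^{1/3}\omega^{5/12}$. ∎

For $a\ne0$, define a unitary operator by

$$U_ag(s)=e\big(s(s-a)/a\big)g(s-a).$$

It satisfies $U_a^*=U_{-a}$. Put $M_f=\sum_{a\ne0}f(a)U_a$. Up to a constant of modulus one, $K(a,b)=p^{-1/2}\left(\frac ap\right)e(b^2/a)$ for $a\neq0$. Hence

$$\|T(f_1,f_2)\|_2=p^{-1/2}\|M_fg\|_2,\qquad f(a)=\Big(\frac ap\Big)f_1(a),\quad g(b)=e(-b)f_2(b).\tag{7}$$

**Claim.** If $|f|\le1_A$, where $A\subset\mathbb F_p^\times$ has size $N$, then

$$\|M_f\|\lesssim(\log p)^{1/3}p^{1/9}N^{3/4}.$$

If $N>p^{2/3}$, then Theorem A gives $\|M_f\|\lesssim p^{1/4}N^{1/2}\le p^{1/12}N^{3/4}$. So assume $N\le p^{2/3}$.

Let $g,h$ be unit singular vectors for the largest singular value of $M_f$. Then

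$$\|M_f\|^3=\langle M_fM_f^*M_fg,h\rangle\le\sum_{(a,b,c)\in A\times(-A)\times A}|\langle U_aU_bU_cg,h\rangle|.\tag{8}$$

To each triple attach

$$x=a+b+c,\qquad y=\frac1a+\frac1b+\frac1c,\qquad w=\frac ab+\frac xc.$$

Composing the three operators gives

$$|\langle U_aU_bU_cg,h\rangle|=|\mathcal E\varphi_x(y,-2w-1)|,\qquad\varphi_x(s)=g(s-x)\overline{h(s)}.$$

Here $\|\varphi_x\|_1\le1$, and the numbers $\omega_x=\|\varphi_x\|_2^2$ sum to $1$.

Call a triple *good* if $(a+b)(b+c)(c+a)(a+b+c)\ne0$. The other triples contribute at most $4N^2$ to (8). A good triple has $x\ne0$ and

$$xy-1=\frac{(a+b)(b+c)(c+a)}{abc}\ne0.$$

At most two good triples share the same $(x,y,w)$. To see this, start from the identity

$$(a+b)\Big(\frac1a+\frac1b\Big)\frac ab=\Big(1+\frac ab\Big)^2.$$

Substituting $a+b=x-c$, $\frac1a+\frac1b=y-\frac1c$ and $\frac ab=w-\frac xc$ gives

$$-yw\,c^2+\big(xy(1+w)-w^2-w-1\big)c+x(w+1-xy)=0.$$

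If all three coefficients vanished, then either $w=0$ and $xy=1$, or $y=0$ and $x=0$. Both cases are excluded, so $c$ has at most two possible values. Given $c$, we know $a/b$ and $a+b\ne0$, and these determine $a$ and $b$.

Let $m_x$ be the number of triples in (8) with sum $x$. Then $m_x\le N^2$ and $\sum m_x=N^3$. Hölder's inequality and Lemma 4 give

$$\|M_f\|^3\lesssim N^2+(\log p)\sum_xm_x^{5/6}\big(p^{1/3}\omega_x^{5/12}+p^{1/6}\omega_x^{1/6}\big).$$

By Hölder's inequality again,

$$\sum_xm_x^{5/6}\omega_x^{5/12}\le\Big(\sum_xm_x^{10/7}\Big)^{7/12}\le N^{9/4},\qquad\sum_xm_x^{5/6}\omega_x^{1/6}\le N^{5/2}.$$

Since $N\le p^{2/3}$, we have $p^{1/6}N^{5/2}\le p^{1/3}N^{9/4}$. This proves the claim.

For general $f$, order its values by decreasing modulus and split them into blocks of sizes $1,2,4,\dots$, the last possibly incomplete. On block $j\ge0$ we have $|f|\le2^{-3j/4}\|f\|_{4/3}$. Summing the claim over the $O(\log p)$ blocks gives

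$$\|M_f\|\lesssim(\log p)^{4/3}p^{1/9}\|f\|_{4/3}.$$

Theorem B now follows from (7). ∎

## 5. Proof of Theorem C

We adapt Pohoata's square-class construction for the Elekes–Rónyai problem [Po], which builds on OpenAI's unit-distance construction and on [BSSZ]. We need a number field of degree comparable to $\log p$ in which the given prime $p$ splits. We obtain it by cutting a tower, as in [HMR].

Let $\mathcal S$ be the set of the $77$ odd primes below $400$. Let $\mathcal P$ be the set of the $1151$ primes between $400$ and $10^4$, and put $L=\prod_{\ell\in\mathcal P}\ell$. Since $\sum_{\ell\le x}\log\ell<x$ for $0<x\le10^8$ [RS], we have

$$\prod_{\ell\in\mathcal S}\ell\le e^{400},\qquad L\le e^{10^4}.$$

**Lemma 5.** For every prime $p>10^4$ and every power of two $d$, there is a totally real field $E$ of degree $d$ such that:

1. $p$ splits completely in $E$;
2. every $\ell\in\mathcal P$ is unramified, with residue degrees at most two;
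3. the discriminant satisfies $\Delta_E\le e^{200d}$.

*Proof.* Write $\operatorname{gen}$ and $\operatorname{rel}$ for the generator and relation ranks of a pro-$2$ group. Let $G$ be the Galois group of the maximal totally real pro-$2$ extension of $\mathbb Q$ unramified outside $\mathcal S$. We use two standard theorems [Ko, Chapters 7 and 11]:

- *Shafarevich:* $G$ is finitely generated and $\operatorname{rel}G\le\operatorname{gen}G+1$.
- *Golod–Shafarevich:* a nontrivial finite $2$-group satisfies $\operatorname{rel}>\operatorname{gen}^2/4$.

The fields $\mathbb Q(\sqrt m)$, for positive $m\equiv1\pmod4$ dividing $\prod_{\mathcal S}\ell$, show that $\operatorname{gen}G\ge76$. Inertia at the primes of $\mathcal S$ is tame, hence procyclic.

Let $\Gamma$ be the quotient of $G$ obtained by killing

- the square of an inertia generator at each prime of $\mathcal S$;
- the square of a Frobenius element at each prime of $\mathcal P$;
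- a Frobenius element at $p$.

These are $1229$ relations, and all but the last lie in the Frattini subgroup. Therefore $\operatorname{gen}\Gamma\ge75$ and

$$\operatorname{rel}\Gamma\le\operatorname{gen}\Gamma+1230<(\operatorname{gen}\Gamma)^2/4.$$

So $\Gamma$ is infinite, and it has an open normal subgroup of index $d$. The corresponding field $E$ satisfies the first two conditions. Its ramification is tame with indices at most two, so $\Delta_E\le\prod_{\mathcal S}\ell^{d/2}\le e^{200d}$. ∎

Let $p$ be large, and let $d$ be the largest power of two with $20000\,d\le\log p$. Then

$$L^{2d}\le p,\qquad d>\frac{\log p}{40000}.$$

Take $E$ from Lemma 5. Let $\mathcal O$ be its ring of integers, and let $\pi:\mathcal O\to\mathbb F_p$ be reduction modulo a prime above $p$.

**Boxes.** View $\mathcal O$ as a lattice in $\mathbb R^d$ of covolume $\Delta_E^{1/2}$. Put $\mathcal B(X)=\mathcal O\cap[-X,X]^d$ and $n=|\mathcal B(L)|$. Taking differences shows that any axis-parallel cube of side $L$ contains at most $n$ lattice points. On average, a translate of such a cube contains $L^d\Delta_E^{-1/2}$ lattice points. Hence

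$$n\ge e^{-100d}L^d,\qquad|\mathcal B(2L)|\le4^dn.\tag{9}$$

A nonzero element of $\ker\pi$ has norm at least $p>(2L)^d$ in absolute value. So $\pi$ is injective on $\mathcal B(L)$.

**Squares.** Put

$$\Omega=\{Lu+v^2:u,v\in\mathcal B(L)\}\subset\mathcal B(2L^2).$$

Every element of $\Omega$ is a square modulo $L$. The ideal $L\mathcal O$ is a product of at least $1151d/2$ distinct primes, each of odd norm greater than $400$. By the Chinese remainder theorem, the number of squares modulo $L$ is at most

$$(401/800)^{1151d/2}L^d\le e^{-397d}L^d.$$

Distinct elements of one class modulo $L$ differ by at least $L$ in some real embedding. Each class therefore meets $\mathcal B(2L^2)$ in at most $(4L+1)^d\le(5L)^d$ points. Thus

$$|\Omega|\le e^{-395d}L^{2d}.\tag{10}$$

**The test sets.** In $\mathbb F_p$, take

$$A_0=L^{-1}\pi(\mathcal B(L)),\qquad A_1=L^{-2}\pi(\Omega),\qquad A_2=L^{-1}\pi(\mathcal B(2L)).$$

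For all $x,y\in A_0$ we have $x+y^2\in A_1$ and $x+y\in A_2$. Hence $\mathcal N\ge n^2$. By (9) and (10),

$$|A_0||A_1||A_2|\le4^de^{-395d}L^{2d}n^2\le pn^2/2.$$

Applying (6) with $\kappa=0$ gives

$$\frac{n^2}2\le p^{1/2}\|T\|\cdot2^de^{-197.5d}L^dn.$$

Using (9) once more, we conclude that

$$p^{1/2}\|T\|\ge\tfrac12e^{96d}\ge\tfrac12p^{0.0024}\ge p^{1/420}$$

for all sufficiently large $p$. ∎

## References

[BB] E. Bombieri and J. Bourgain, *A problem on sums of two squares*, Int. Math. Res. Not. (2015).

[BC] J. Bourgain and M.-C. Chang, *Nonlinear Roth type theorems in finite fields*, Israel J. Math. 221 (2017).

[Bo] E. Bombieri, *On exponential sums in finite fields, II*, Invent. Math. 47 (1978).

[BSSZ] T. F. Bloom, W. Sawin, C. Schildkraut and D. Zhelezov, *The sum-product conjecture is false for real numbers*, arXiv:2605.28781.

[De] P. Deligne, *La conjecture de Weil, II*, Publ. Math. IHÉS 52 (1980).

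[DLS] D. Dong, X. Li and W. Sawin, *Improved estimates for polynomial Roth type theorems in finite fields*, J. Anal. Math. 141 (2020).

[HL] G.-D. Hong and Z. L. Lim, *Three term rational function progressions in finite fields*, arXiv:2401.01137.

[HMR] F. Hajir, C. Maire and R. Ramakrishna, *Cutting towers of number fields*, Ann. Math. Québec 45 (2021).

[Ko] H. Koch, *Galois Theory of $p$-Extensions*, Springer, 2002.

[KW] N. Kavrut and S. Wu, *A bilinear estimate in $\mathbb F_p$*, arXiv:2401.07925.

[L1] M. Lewko, *An improved non-linear Roth-type theorem in finite fields*, arXiv:2604.27501.

[L2] M. Lewko, *A Szemerédi–Trotter theorem in arbitrary fields*, arXiv:2609.27023.

[Pe] S. Peluse, *Three-term polynomial progressions in subsets of finite fields*, Israel J. Math. 228 (2018).

[Po] C. Pohoata, *Split primes and the Elekes–Rónyai problem*, arXiv:2606.13619.

[RS] J. B. Rosser and L. Schoenfeld, *Approximate formulas for some functions of prime numbers*, Illinois J. Math. 6 (1962).
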